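# Sharp threshold, generic scattering and blow-up for the focusing Davey–Stewartson II equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $L^2$ datum, we determine the lifespan and the scattering behaviour of the focusing Davey–Stewartson II flow from the zero modes of a family of Dirac operators. We deduce that the mass of the lump is the sharp threshold for global existence and scattering, and that generic data of arbitrary mass are global and scatter. For Schwartz data, we show that blow-up concentrates quantized mass at finitely many points, with a lump profile below twice the threshold. We construct Schwartz blow-up solutions with every rate $(T-t)^{-n}$ and mass arbitrarily close to the threshold, and we prove blow-up for explicit Gaussians.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$ and put $\partial=\frac12(\partial_x-i\partial_y)$. The focusing Davey–Stewartson II equation is
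$$
iq_t+(\partial^2+\bar\partial^2)q+4q\,\mathrm{Re}\big(\partial\bar\partial^{-1}|q|^2\big)=0,\qquad q(0)=q_0. \tag{DS}
$$
It is $L^2$-critical and conserves the mass $M(q)=\int|q|^2$. It has stationary solutions of mass $\pi$, the *lumps*
$$
Q_{\lambda,a}(z)=\frac{\lambda}{|z-a|^2+|\lambda|^2},\qquad \lambda\in\mathbb C\setminus\{0\},\ a\in\mathbb C .
$$

### Previous results

The defocusing equation is globally well posed and scatters in $L^2$, by Nachman–Regev–Tataru [17], following Perry [19]. For (DS), the following was known.

- Local well-posedness holds in $L^2$, and small data are global [9, 21, 4].
- For a dense set of large analytic data, Lakshtanov–Vainberg [16] construct generalized solutions, which may be singular on an analytic variety.
- The lump is spectrally unstable [8, 20].
- Blow-up is known through exact solutions. Ozawa's [18] has mass $\pi$ and is not in $H^1$. The rational examples of Taimanov [22] and Huang [11] decay algebraically, and their masses are multiples of $\pi$.

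Klein and Saut [14] record two open problems: to find the precise $L^2$ bound that excludes blow-up, and to prove blow-up for data such as a Gaussian. Klein and Stoilov [15, Conjecture 1.1] conjecture that a smooth blow-up solution whose datum has a single maximum is a lump of width $\sim T-t$ plus a bounded remainder.

### New results

A *zero mode* of $f\in L^2(\mathbb C)$ is a nonzero solution $(u,v)\in X:=L^4(\mathbb C;\mathbb C^2)$ of
$$
\bar\partial u=fv,\qquad \partial v=-\bar f u. \tag{1.1}
$$
For $(s,w)\in\mathbb R\times\mathbb C$, put
$$
\theta_{s,w}(\zeta)=2\,\mathrm{Re}(s\zeta^2-w\zeta),\qquad f_{s,w}=e^{i\theta_{s,w}}q_0,
$$
$$
E(q_0)=\{(s,w): f_{s,w}\text{ has a zero mode}\}.
$$
Let $T_+$ be the forward lifespan of the solution.

**Theorem 1 (Exact criterion).** Let $q_0\in L^2$. Then $E(q_0)$ is compact. Let $s_+$ be the maximum of $s$ on $E(q_0)$, with $s_+=-\infty$ if this set is empty.

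1. If $s_+<0$, then $T_+=\infty$ and $q$ scatters forward in time.
2. If $s_+=0$, then $T_+=\infty$ and $q$ does not scatter forward in time.
3. If $s_+>0$, then $T_+=1/(4s_+)$.

The solution is global and scatters in both directions if and only if $E(q_0)=\emptyset$.

**Theorem 2 (Sharp threshold).** If $M(q_0)\le\pi$, the solution is global and scatters in both directions, unless $q_0=e^{-i\theta_{s,w}}Q_{\lambda,a}$ for some $s,w,\lambda,a$. For every $\epsilon>0$, some $C_c^\infty$ datum of mass less than $\pi+\epsilon$ blows up in finite time.

The exceptional data give the travelling lumps ($s=0$) and Ozawa's solutions ($s\neq0$).

**Theorem 3 (Generic scattering).** The data whose solutions are global and scatter in both directions form an open dense subset of $L^2$. The same holds in the Schwartz space $\mathcal S$.

**Theorem 4 (Structure of blow-up).** Let $q_0\in\mathcal S$ and $T=T_+<\infty$.

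(a) There are finitely many distinct points $z_j$, integers $m_j\ge1$ and $q^*\in L^2$ such that, as $t\uparrow T$, $q(t)\to q^*$ locally smoothly away from the $z_j$, and
$$
|q(t)|^2\rightharpoonup|q^*|^2+\pi\sum_j m_j\delta_{z_j},\qquad M(q_0)=M(q^*)+\pi\sum_j m_j .
$$

(b) Suppose every $m_j=1$, which is automatic if $M(q_0)<2\pi$. Then there are functions $\lambda_j(t),z_j(t)$, smooth near $T$, with $\lambda_j(T)=0$ and $z_j(T)=z_j$, such that
$$
q(t)-\sum_jQ_{\lambda_j(t),z_j(t)}
$$
stays bounded in $L^\infty$ and converges to $q^*$ in $L^2$ as $t\uparrow T$.

**Theorem 5 (Examples).**

(a) For every integer $n\ge1$ and every $\epsilon>0$, there is a Schwartz solution of mass less than $\pi+\epsilon$ with $\|q(t)\|_\infty\sim c\,(T-t)^{-n}$ for some $c>0$. The modulus of its datum has a single global maximum.

(b) The solution with datum $Ae^{-|z|^2}$ scatters if $0\le A\le\sqrt2$, and blows up in finite time if $3/2\le A<2$. This blow-up persists under small $L^2$ perturbations that preserve the symmetries $q_0(-z)=q_0(z)$ and $q_0(i\bar z)=\overline{q_0(z)}$.

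Thus, for Schwartz data of mass below $2\pi$, the profile and bounded remainder conjectured in [15] are correct, but the conjectured rate is not universal. We do not describe the profile when $m_j\ge2$, and we do not treat Gaussians with $A\ge2$.

### The idea

Our argument has a parallel in the mechanism found by Kim, Kim and Kwon [13] for the Calogero–Moser derivative NLS. There, first-order operators of Bogomol'nyi type, tied to the Lax pair, conjugate the linearized dynamics to a free Schrödinger flow. The radiation is controlled without a bootstrap, and blow-up becomes a codimension-one condition on finitely many kernel parameters.

For (DS), we use a conjugation that is exact and nonlinear. The free flow becomes multiplication by $e^{i\theta_{s,w}}$, and the conjugation fails only at zero modes. A Bogomol'nyi inequality shows that a zero mode costs mass at least $\pi$. Having a zero mode imposes four real conditions on the three variables $(s,w)$, which explains Theorem 3.

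The Dirac system and the dressing computation in §3 come from [6, 3]. Quadratic phases appear in inverse problems in [5, 1], and a determinant for the exceptional set appears in [20]. Lemma 2.1 is an $L^2$ version of Bär's inequality [2] and of the simplest quaternionic Plücker inequality [7]. Quantized rates for Calogero–Moser models are found in [12, 23].

### Standard facts

**(F1) Local theory** ([9] and the usual Strichartz argument). The propagator $S(t)=e^{it(\partial^2+\bar\partial^2)}$ has kernel $(2\pi|t|)^{-1}e^{i\,\mathrm{Re}\,z^2/2t}$ and maps $L^2$ to $L^4_{t,z}$. Each $q_0\in L^2$ has a unique maximal solution in $C_tL^2\cap L^4_{t,\rm loc}L^4_z$. It is forward global and scatters, meaning that $S(-t)q(t)$ converges in $L^2$, if and only if $q\in L^4([0,T_+)\times\mathbb C)$. For $0<T\le\infty$, the data with a solution in $L^4([0,T)\times\mathbb C)$ form an open set, and on this set the solution depends continuously on the datum in that norm.

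**(F2) Cauchy transforms** (see [19, §§2–3]). Let $\mathcal Ch=\frac1{\pi\zeta}*h$ and $\bar{\mathcal C}h=\frac1{\pi\bar\zeta}*h$. For $h\in L^{4/3}$, the function $\mathcal Ch$ is the unique $L^4$ solution of $\bar\partial u=h$, and
$$
\|\mathcal Ch\|_4+\|\nabla\mathcal Ch\|_{4/3}\lesssim\|h\|_{4/3},\qquad \|\bar{\mathcal C}h\|_4\asymp\|\mathcal Ch\|_4 .
$$
For $f\in L^2$ and $2<p<\infty$, the map $h\mapsto\mathcal C(fh)$ is compact on $L^p$, with norm $\lesssim_p\|f\|_2$.

**(F3)** [17, Corollary 2.2]. Let $\mathcal M$ be the Hardy–Littlewood maximal operator and $\hat h(w)=\frac1\pi\int e^{i\theta_{0,w}}h$. Then
$$
\|\mathcal C(e^{i\theta_{0,w}}h)\|_4^2\lesssim\|h\|_2\,\mathcal M\hat h(w).
$$

**(F4) Subharmonic functions** [10]. On a disc, a sequence of subharmonic functions that is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$. If $W\not\equiv-\infty$ is subharmonic, the measure $\partial\bar\partial W$ gives a point $w_0$ the mass
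$$
\frac\pi2\lim_{\delta\to0}\frac{\max_{|w-w_0|=\delta}W}{\log\delta}.
$$

## 2. Zero modes

On $X$, define
$$
\mathcal T_f(u,v)=\big(\mathcal C(fv),\,-\bar{\mathcal C}(\bar fu)\big),\qquad J(u,v)=(\bar v,-\bar u).
$$
The operator $\mathcal T_f$ is compact and depends real-linearly on $f$. The zero modes are the nonzero elements of $\ker(I-\mathcal T_f)$. The antilinear map $J$ commutes with $\mathcal T_f$, and $J^2=-1$. We write $\mathcal T_{s,w}$ for $\mathcal T_{f_{s,w}}$.

If $\langle\zeta\rangle^Nh\in L^4$ for all $N$, then
$$
\zeta^N\mathcal Ch=\sum_{n=1}^N\zeta^{N-n}\,\frac1\pi\int\eta^{n-1}h(\eta)\,d\eta+\mathcal C(\zeta^Nh), \tag{2.1}
$$
and the last term lies in $L^4\cap L^\infty$.

**Lemma 2.1.** Let $\Phi=(u,v)$ be a zero mode of $f\in L^2$. Then $\Phi\ne0$ almost everywhere, and $M(f)\ge\pi$. Equality forces $f$ to be a lump. If $\Phi=O(|\zeta|^{-2})$ at infinity, then $M(f)\ge2\pi$.

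*Proof.* Put $\psi=(u,\bar v)$, $\varrho=|\psi|^2$ and $\omega=\psi_1\partial\psi_2-\psi_2\partial\psi_1$. Then $\bar\partial\psi=f(\bar\psi_2,-\bar\psi_1)$ is pointwise orthogonal to $\psi$. When $f$ and $\psi$ are smooth, it follows that
$$
\partial\varrho=\langle\partial\psi,\psi\rangle,\qquad \partial\bar\partial\varrho=|\partial\psi|^2-|f|^2\varrho .
$$
Since $\varrho|\partial\psi|^2-|\langle\partial\psi,\psi\rangle|^2=|\omega|^2$, we obtain, for $\epsilon>0$,
$$
\partial\bar\partial\log(\varrho+\epsilon)+|f|^2\ge\frac{|\omega|^2}{(\varrho+\epsilon)^2}. \tag{2.2}
$$

For general $f$, take a disc $D$ so small that $\|\mathcal T_{f1_D}\|<1$. Choose $f_n\in C_c^\infty(D)$ tending to $f1_D$ in $L^2$, and put $\Phi_n=(I-\mathcal T_{f_n})^{-1}(I-\mathcal T_{f1_D})\Phi$. Then $\Phi_n$ solves (1.1) in $D$ with potential $f_n$, so it is smooth there. Also $\Phi_n\to\Phi$ in $L^4$ and $\nabla\Phi_n\to\nabla\Phi$ in $L^{4/3}$. By Fatou's lemma, (2.2) holds in distributions on $D$, and hence on $\mathbb C$.

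On any disc, add to $\log(\varrho+\epsilon)$ a fixed solution $U$ of $\partial\bar\partial U=|f|^2$. This gives subharmonic functions that decrease as $\epsilon\downarrow0$. Since $\Phi\not\equiv0$, (F4) on large discs shows that $W=\log\varrho\in L^1_{\rm loc}$. Hence $\Phi\neq0$ almost everywhere, and
$$
\nu:=\partial\bar\partial W+|f|^2\ge|\omega|^2/\varrho^2
$$
is a positive measure. The mean $W_R$ of $W$ over $|\zeta|=R$ satisfies $R\,\partial_RW_R=\frac2\pi\big(\nu(B_R)-\int_{B_R}|f|^2\big)$. Therefore
$$
\lim_{R\to\infty}\frac{W_R}{\log R}=\frac2\pi\big(\nu(\mathbb C)-M(f)\big). \tag{2.3}
$$

Next, $\Phi\in L^p$ for every $2<p<\infty$. To see this, split $f=f_1+f_2$ with $f_1\in C_c^\infty$ and $\|f_2\|_2$ small, and write $\Phi=(I-\mathcal T_{f_2})^{-1}\mathcal T_{f_1}\Phi$. Jensen's inequality now gives $\int^\infty e^{pW_R/2}R\,dR<\infty$ for all $p>2$. So the limit (2.3) is at most $-2$, that is,
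$$
M(f)\ge\pi+\nu(\mathbb C).
$$
If $\Phi=O(|\zeta|^{-2})$, the limit is at most $-4$, so $M(f)\ge2\pi$.

Suppose $M(f)=\pi$. Then $\nu=0$ and $\omega=0$. The function $W$ is superharmonic, so $\varrho$ is locally bounded away from zero. The chain rule applies to $\chi=\psi/\varrho$ and gives $\partial\chi=0$.

We have $\log|\chi|=-W/2$ and $\log^+|\chi|\le-W/2+|\psi|$. By (2.3), the means over $B_R$ of the subharmonic functions $\log|\chi|$ and $\log^+|\chi|$ are both $(1+o(1))\log R$. Thus $\chi$ is a polynomial in $\bar\zeta$ of degree one: $\chi=\bar\zeta a+b$ with $a,b\in\mathbb C^2$. It has no zero, since $1/|\chi|\in L^4$. Finally,
$$
f=\frac{\psi_2\bar\partial\psi_1-\psi_1\bar\partial\psi_2}{\varrho}=\frac{\det(a,b)}{|\bar\zeta a+b|^2}.
$$
This is a lump with $\lambda=\det(a,b)/|a|^2$. ∎

By (2.1) and the symmetry $J$, the lemma has the following consequence.

**Corollary 2.2.** If $f\in\mathcal S$ and $M(f)<2\pi$, then $(u,v)\mapsto(\int fv,\int\bar fu)$ is injective on $\ker(I-\mathcal T_f)$. This kernel therefore has complex dimension $0$ or $2$.

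**Lemma 2.3 (Transversality).** Let $\Phi=(u,v)$ be a zero mode of $f\in L^2$. There is a finite-dimensional real space $V\subset C_c^\infty$ such that
$$
X\times V\to X,\qquad(\Phi',k)\mapsto(I-\mathcal T_f)\Phi'-\mathcal T_k\Phi
$$
is onto. Consequently, $f$ is an $L^2$ limit of $C_c^\infty$ potentials that have zero modes.

*Proof.* Since $I-\mathcal T_f$ is Fredholm, it suffices to show that no nonzero real functional annihilates the range when $k$ runs over all of $C_c^\infty$.

Write such a functional as $\mathrm{Re}\int(au'+bv')$ with $a,b\in L^{4/3}$, and put $\alpha=\mathcal Ca$, $\beta=\bar{\mathcal C}b$. Its value on $\mathcal T_k(u',v')$ is $\mathrm{Re}\int(\bar k\beta u'-k\alpha v')$. Annihilation therefore means
$$
\bar\partial\alpha=\bar f\beta,\qquad\partial\beta=-f\alpha,\qquad F:=\alpha v-\bar\beta\bar u=0 .
$$
The function $H=\alpha u+\bar\beta\bar v$ lies in $L^2$ and satisfies $\bar\partial H=fF-\bar f\bar F=0$. So $H=0$. But
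$$
|F|^2+|H|^2=(|\alpha|^2+|\beta|^2)|\Phi|^2,
$$
and $\Phi\neq0$ almost everywhere. Hence $\alpha=\beta=0$.

For the last assertion, the implicit function theorem solves $(I-\mathcal T_{f'+k})\Phi'=0$ for all $f'$ near $f$, with $(\Phi',k)\to(\Phi,0)$ as $f'\to f$. Take $f'\in C_c^\infty$. ∎

**Lemma 2.4 (Oscillation).**

(a) For $h\in\mathcal S$ and $|s|\ge1$, we have $\|\mathcal C(e^{i\theta_{s,w}}h)\|_4\lesssim_h|s|^{-3/4}$, uniformly in $w$.

(b) For $q_0\in L^2$, the set $E(q_0)$ is compact. On any closed set disjoint from it, $\|(I-\mathcal T_{s,w})^{-1}\|$ is bounded, uniformly for data in some $L^2$ neighbourhood of $q_0$.

*Proof.* Put $m=\bar\partial\theta_{s,w}=2s\bar\zeta-\bar w$. If $h$ vanishes near the zero of $m$, then
$$
i\,\mathcal C(e^{i\theta}h)=e^{i\theta}h/m-\mathcal C\big(e^{i\theta}\bar\partial(h/m)\big). \tag{2.4}
$$
Split $h$ by a smooth cutoff at distance $\delta=|s|^{-1/2}$ from that zero. By (F2), the inner part contributes $O(\delta^{3/2})$. By (2.4), the outer part contributes $O(|s|^{-1}\delta^{-1/2})$. This proves (a).

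For $h\in C_c^\infty$, bounded $s$ and large $|w|$, (2.4) gives the bound $O(1/|w|)$. By density, the operators $\mathcal Ce^{i\theta_{s,w}}:L^{4/3}\to L^4$ tend to zero strongly as $|s|+|w|\to\infty$.

By Rellich's theorem, the set $\{q_0h:\|h\|_4+\|\nabla h\|_{4/3}\le1\}$ is precompact in $L^{4/3}$. Together with (F2), this gives $\|\mathcal T_{s,w}^2\|\to0$. Hence $\|\mathcal T_{s,w}^2\|\le\frac12$ outside a fixed compact set, for all data near $q_0$. On that compact set, $\mathcal T_{s,w}$ is norm continuous jointly in $(s,w)$ and the datum. This proves (b). ∎

## 3. Conjugation to the free flow

Let $q_0\in\mathcal S$, $(s,w)\notin E=E(q_0)$ and $f=f_{s,w}$. For each $c\in\mathbb C^2$, system (1.1) has exactly one solution in $c+X$. For $c=(0,1)$, it is
$$
\Phi=(u,v)=(0,1)+(I-\mathcal T_f)^{-1}(\mathcal Cf,0). \tag{3.1}
$$
For $c=(1,0)$, it is $J\Phi$. By (2.1), as $\zeta\to\infty$,
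$$
u=\frac r\zeta+\frac{r_2}{\zeta^2}+\cdots,\qquad v=1-\frac{ig}{\bar\zeta}+\cdots,
$$
where
$$
r=\frac1\pi\int fv,\qquad r_2=\frac1\pi\int\zeta fv,\qquad g=-\frac i\pi\int\bar fu .
$$
These coefficients are smooth in $(s,w)\notin E$, and the expansions can be differentiated in $(s,w)$.

**Lemma 3.1.** Let $\Omega$ be a closed set, disjoint from $E$, on which $s$ is bounded. On $\Omega$, $g$ is bounded, and $r$ and all its derivatives decay rapidly in $w$. The bounds are uniform along sequences of data converging to $q_0$ in $\mathcal S$.

*Proof.* The bound for $g$ follows from (3.1) and Lemma 2.4.

Write $r=\mathcal R(f)$. By (3.1), each derivative of the functional $\mathcal R$ on $L^1\cap L^2$ is bounded in terms of $\|f\|_{L^1\cap L^2}$ and $\|(I-\mathcal T_f)^{-1}\|$. Also, $\mathcal R$ is translation invariant, and $\mathcal R(cf)=c\,\mathcal R(f)$ when $|c|=1$. Hence
$$
e^{2i\,\mathrm{Re}(w\eta)}r(s,w)=\mathcal R\big(e^{i\theta_{0,w}}f_{s,0}(\cdot+\eta)\big).
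$$
At $\eta=0$, every derivative of the right side in $(s,w,\eta)$ is bounded on $\Omega$. Therefore so is every derivative of $w^j\bar w^kr$. ∎

**Lemma 3.2.** Off $E$,
$$
g_w=|r|^2,\qquad r_w+\bar gr=-ir_2. \tag{3.2}
$$
If $I$ is an interval and $(I\times\mathbb C)\cap E=\emptyset$, then on $I\times\mathbb C$
$$
-ir_s+(\partial^2+\bar\partial^2)r+4r\,\mathrm{Re}(\partial\bar\partial^{-1}|r|^2)=0. \tag{3.3}
$$

*Proof.* Let $P=i(s\zeta^2-w\zeta)$. A pair $(u,v)$ solves (1.1) with potential $f_{s,w}$ exactly when $(e^{-P}u,e^{-\bar P}v)$ solves it with the fixed potential $q_0$. So the following operators map solutions to solutions:
$$
\nabla_w(u,v)=(u_w+i\zeta u,\ v_w),\qquad \nabla_{\bar w}(u,v)=(u_{\bar w},\ v_{\bar w}-i\bar\zeta v),
$$
$$
\nabla_s(u,v)=(u_s-i\zeta^2u,\ v_s+i\bar\zeta^2v).
$$
By (2.1), $\nabla_w\Phi\in(ir,0)+X$. Uniqueness gives $\nabla_w\Phi=irJ\Phi$. Comparing the coefficients of $1/\zeta$ and $1/\bar\zeta$ yields (3.2).

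Similarly, the solution $(i\nabla_s+\nabla_w^2-\nabla_{\bar w}^2)\Phi$ equals
$$
\big(iu_s+u_{ww}-u_{\bar w\bar w}+2i\zeta u_w,\ \ iv_s+v_{ww}-v_{\bar w\bar w}+2i\bar\zeta v_{\bar w}\big).
$$
It lies in $(2ir_w,2g_{\bar w})+X$, so it is $2ir_wJ\Phi+2g_{\bar w}\Phi$. The coefficient of $1/\zeta$ in the first component gives
$$
ir_s+r_{ww}-r_{\bar w\bar w}+2i\partial_wr_2=-2r_w\bar g+2g_{\bar w}r .
$$
Eliminating $r_2$ by (3.2), we obtain
$$
-ir_s+r_{ww}+r_{\bar w\bar w}+4r\,\mathrm{Re}\,\partial_w\bar g=0 .
$$
For $s\in I$, the function $\bar g-\mathcal C|r|^2$ is entire and bounded in $w$, hence constant. This proves (3.3). ∎

**Proposition 3.3 (Solution formula).** Let $q_0\in\mathcal S$ and $0<T\le\infty$, and assume $s_+<1/(4T)$. Put $K=\sup_{s\ge1/(4T),\,w}\|(I-\mathcal T_{s,w})^{-1}\|$. The solution of (DS) exists on $[0,T)$ and is given for $t>0$ by
$$
q(t,z)=\frac1{2t}\,e^{i\,\mathrm{Re}\,z^2/2t}\;r\Big(\frac1{4t},\frac z{2t}\Big). \tag{3.4}
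$$
Moreover, $\|q\|_{L^4([0,T)\times\mathbb C)}\lesssim(1+KM(q_0))\|q_0\|_2$.

*Proof.* Define $q$ by (3.4). The chain rule shows that the left side of (DS) equals $(2t)^{-3}e^{i\,\mathrm{Re}\,z^2/2t}$ times the left side of (3.3). So $q$ is a Schwartz solution for $0<t<T$.

Put $r^0=\frac1\pi\int f$. Replacing $r$ by $r^0$ in (3.4) gives exactly $S(t)q_0$. Since $v=1-\bar{\mathcal C}(\bar fu)$,
$$
|r-r^0|=\frac1\pi\Big|\int(\bar{\mathcal C}f)\,\bar fu\Big|\lesssim K\|q_0\|_2\|\mathcal Cf\|_4^2 .
$$
Applying (F3) with $h=f_{s,0}$, we obtain
$$
|q(t)|\lesssim(1+KM(q_0))\,\mathcal M\big(S(t)q_0\big).
$$
This gives the $L^4$ bound and a bound in $L^\infty_tL^2$. Applying Lemma 2.4(a) instead gives $\|q(t)-S(t)q_0\|_\infty=O(t^{1/2})$. Hence $q(t)\rightharpoonup q_0$ in $L^2$ as $t\to0$.

The nonlinearity lies in $L^{4/3}_{t,z}$. We may therefore let the initial time tend to $0$ in Duhamel's formula, which identifies $q$ with the solution in (F1). ∎

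## 4. Generic absence of zero modes

**Proposition 4.1.** For each $q_0\in\mathcal S$, there is a finite-dimensional real space $V\subset C_c^\infty$ such that $E(q_0+k)=\emptyset$ for almost every small $k\in V$.

*Proof.* By Lemma 2.4 and the compactness of $\mathcal T_{s,w}$, the set
$$
Z=\{(s,w,\Phi):\|\Phi\|_X=1,\ \mathcal T_{s,w}\Phi=\Phi\}
$$
is compact. Surjectivity is an open condition. So Lemma 2.3 and a finite cover of $Z$ give a single space $V$ for which the smooth map
$$
F(k,s,w,\Phi)=\big(I-\mathcal T_{e^{i\theta_{s,w}}(q_0+k)}\big)\Phi
$$
is a submersion at every point of $\{0\}\times Z$.

As $k\to0$, normalized zeros of $F$ subconverge to points of $Z$, again by Lemma 2.4. Hence, for $k$ in a small ball, $F$ is a submersion at every zero with $\Phi\ne0$. Its derivative has real index $\dim V+3$, so these zeros form a manifold of that dimension.

The projection of this manifold to $V$ is constant in the four independent real directions $\Phi,\ i\Phi,\ J\Phi,\ iJ\Phi$. Its rank is therefore everywhere at most $\dim V-1$. By Sard's theorem, its image has measure zero. ∎

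## 5. A determinant and mass quantization

**Lemma 5.1.** For $q_0\in\mathcal S$, there are smooth functions $\tau\ge0$ and $\gamma$ on $\mathbb R\times\mathbb C$ with the following properties.

1. $E=\{\tau=0\}$, and $\tau r$ extends smoothly across $E$.
2. $\|(I-\mathcal T_{s,w})^{-1}\|\lesssim\tau^{-1/2}$. The two sides are comparable near any point where the kernel has dimension two.
3. $\bar g=\tau_w/\tau+\gamma$ off $E$.

They can be chosen to depend smoothly on small perturbations of $q_0$ in $\mathcal S$. If $q_0$ is even, $\tau$ is even in $w$.

*Proof.* Write $\mathcal T=\mathcal T_{s,w}$. Since $|f_{s,w}|=|q_0|$, (F2) shows that these operators map the unit ball into one compact set. Let $\Pi$ average over the squares of a finite grid symmetric about $0$, and vanish outside the grid. For a large, fine grid, $\|(I-\Pi)\mathcal T\|\le\frac12$ for all $(s,w)$ and all nearby data. Put
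$$
G=I-(I-\Pi)\mathcal T,\qquad \Lambda=(I-\Pi\mathcal TG^{-1})|_{\operatorname{Ran}\Pi},\qquad\tau=\det\Lambda .
$$
Then $I-\mathcal T=(I-\Pi\mathcal TG^{-1})G$, and off $E$
$$
(I-\mathcal T)^{-1}=G^{-1}+G^{-1}\Lambda^{-1}\Pi\mathcal TG^{-1}.
$$
With Cramer's rule, this proves (1). It also gives $\|(I-\mathcal T)^{-1}\|\asymp\|\Lambda^{-1}\|$.

The matrix $\Lambda$ is uniformly bounded and commutes with the antiunitary map $J$, where $J^2=-1$. Hence $\tau\ge0$, and the singular values of $\Lambda$ have even multiplicity. This proves (2). If $q_0$ is even, the map $(u,v)\mapsto(-u(-\cdot),v(-\cdot))$ conjugates $\mathcal T_{s,w}$ to $\mathcal T_{s,-w}$ and commutes with $\Pi$. So $\tau$ is even.

For (3), put $A=\bar{\mathcal C}\bar f\,\mathcal Cf$, where $f$ and $\bar f$ act by multiplication. Factor
$$
I-\mathcal T=LDU=\begin{pmatrix}I&0\\ \bar{\mathcal C}\bar f&I\end{pmatrix}\begin{pmatrix}I&0\\0&I+A\end{pmatrix}\begin{pmatrix}I&-\mathcal Cf\\0&I\end{pmatrix}.
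$$
We have $\partial_wf=-i\zeta f$ and $\partial_w\bar f=i\zeta\bar f$. By (2.1), $A_w$ therefore has rank one:
$$
A_wh=\frac i\pi\Big(\int fh\Big)\,\bar{\mathcal C}(\bar f).
$$
The operator $\tilde G=L^{-1}GU^{-1}$ is invertible everywhere and differs from $D$ by a smooth family of bounded finite rank. So $\gamma=\operatorname{Tr}(\tilde G_w\tilde G^{-1})$ is well defined and smooth. Since $\tau=\det(D\tilde G^{-1})$, Jacobi's formula gives
$$
\frac{\tau_w}\tau+\gamma=\operatorname{Tr}\big((I+A)^{-1}A_w\big)=\frac i\pi\int f\,(I+A)^{-1}\bar{\mathcal C}(\bar f).
$$
Conjugating the integral equations for $(u,v)$ gives $(I+A)\bar u=\bar{\mathcal C}(\bar f)$. The right side is thus $\frac i\pi\int f\bar u=\bar g$. ∎

Combining (3) with (3.2), we obtain, off $E$,
$$
|r|^2=\partial\bar\partial\log\tau+h, \tag{5.1}
$$
where $h=\mathrm{Re}\,\gamma_{\bar w}$ is smooth everywhere.

**Proposition 5.2 (Plancherel identity).** Let $q_0\in\mathcal S$ and $s_0\in\mathbb R$. Then $\tau(s_0,\cdot)$ has finitely many zeros $w_j$, of finite even orders $2m_j$. The measure
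$$
\mu=|r(s_0,\cdot)|^2+\pi\sum_jm_j\delta_{w_j}
$$
has total mass $M(q_0)$. If $s\to s_0$ through levels that do not meet $E$, then $|r(s,\cdot)|^2\rightharpoonup\mu$.

*Proof.* If $E=\emptyset$, then $\|r(s)\|_2^2=M(q_0)$. For $s>0$ this follows from (3.4), and it extends to all $s$ because (3.3) conserves mass.

In general, take $q_n\to q_0$ in $\mathcal S$ and $s_n\to s_0$, such that the level $s_n$ does not meet $E(q_n)$. Such sequences exist by Proposition 4.1. Let $\tau_n,r_n$ be the corresponding functions of $w$ at level $s_n$.

On any large disc, (5.1) shows that $\log\tau_n+C|w|^2$ is subharmonic, for a fixed $C$. Also, $\tau_n\to\tau(s_0,\cdot)$ uniformly there, and the limit is not identically zero because $E$ is compact. By Fatou's lemma, $\log\tau(s_0,\cdot)+C|w|^2$ is subharmonic. By (F4), the logarithms converge in $L^1_{\rm loc}$. Hence
$$
|r_n|^2\rightharpoonup\mu':=\partial\bar\partial\log\tau(s_0,\cdot)+h(s_0,\cdot).
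$$

By (F4) and Taylor's theorem, the mass of $\mu'$ at a zero of $\tau(s_0,\cdot)$ is $\pi/2$ times the order of that zero. So this order is finite, and it is even because $\tau\ge0$. The zero set is compact and each of its points has mass at least $\pi$, so it is finite. By (5.1), $\mu'=\mu$.

Lemma 3.1 prevents loss of mass at infinity. Choosing $q_n$ with $E(q_n)=\emptyset$ gives $\mu(\mathbb C)=\lim M(q_n)=M(q_0)$. ∎

**Proof of Theorems 1 and 4(a).** Let $q_0\in L^2$, and let $0<T\le\infty$ satisfy $s_+<1/(4T)$. Approximate $q_0$ in $L^2$ by Schwartz data. By Lemma 2.4 and Proposition 3.3, their solutions are uniformly bounded in $L^4([0,T)\times\mathbb C)$. By (F1), $q$ obeys the same bound on $[0,\min(T,T_+))$, and so $T_+\ge T$. This proves case 1, global existence in case 2, and $T_+\ge1/(4s_+)$ in case 3.

Now let $q_0\in\mathcal S$ and $s_+>0$. By (3.4) and Proposition 5.2, $|q(t)|^2$ converges to a measure with an atom as $t\uparrow1/(4s_+)$. So $T_+=1/(4s_+)$. The same two results give Theorem 4(a), with $z_j=2T_+w_j$ and with $q^*$ defined by (3.4) at $t=T_+$.

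Next, let $q_0\in L^2$, $s_+\ge0$ and $(s_+,w)\in E(q_0)$. By Lemma 2.3, there are $f_n\in C_c^\infty$ with zero modes such that $f_n\to f_{s_+,w}$ in $L^2$. Take $s_n>s_+$ with $s_n\to s_+$. The data $e^{-i\theta_{s_n,w}}f_n$ converge to $q_0$. By the Schwartz case, their lifespans are at most $1/(4s_n)<1/(4s_+)$. The openness statement in (F1) now excludes $T_+>1/(4s_+)$ when $s_+>0$, and excludes scattering when $s_+=0$.

Finally, $q(-t,iz)$ also solves (DS), and this rotation reverses the sign of $s$ on $E$. This gives the two-sided statement. ∎

**Proof of Theorem 3.** The condition $E=\emptyset$ is open by Lemma 2.4 and dense by Proposition 4.1. Apply Theorem 1. ∎

The first assertion of Theorem 2 follows from Theorem 1 and Lemma 2.1. The second is proved in §7.1.

## 6. The blow-up profile

**Lemma 6.1.** Let $q_0\in\mathcal S$, and suppose $\tau(s_0,\cdot)$ vanishes to order two at $w_0$. There are smooth functions $w(s),\kappa(s)$, with $w(s_0)=w_0$ and $\kappa(s_0)=0$, such that near $(s_0,w_0)$
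$$
\tau\asymp|w-w(s)|^2+|\kappa(s)|^2 .
$$
Whenever $\kappa(s)\ne0$, we also have $r(s,w)=Q_{\kappa(s),w(s)}(w)+O(1)$, uniformly near $(s_0,w_0)$.

*Proof.* The function $b=\tau r$ is smooth. By (5.1) and continuity,
$$
|b|^2=\tau\tau_{w\bar w}-|\tau_w|^2+h\tau^2. \tag{6.1}
$$
Write the quadratic part of $\tau(s_0,w_0+y)$ as $a|y|^2+\mathrm{Re}(cy^2)$, where $a>0$. The quadratic part of the right side of (6.1) is then $-a\,\mathrm{Re}(cy^2)-|c|^2|y|^2$. It must be nonnegative, so $c=0$.

Thus $w_0$ is a nondegenerate minimum, and it continues to a smooth curve of minima $w(s)$. Divide $\tau$ and $b$ by $\tau_{w\bar w}(s,w(s))$. This preserves (6.1) and Lemma 5.1. Put $y=w-w(s)$ and $\kappa=b(s,w(s))$. Then
$$
\tau=\tau_0(s)+|y|^2+\mathrm{Re}\big(c(s)y^2\big)+O(|y|^3).
$$
At $y=0$, (6.1) gives $\tau_0=|\kappa|^2+O(|\kappa|^4)$. This proves the first claim.

Suppose $\kappa\neq0$. By (3.2) and Lemma 5.1,
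$$
b_w=-\tau(ir_2+\gamma r)=O(\tau^{1/2}).
$$
So $b_w=O(|\kappa|)$ at $y=0$. Applying $\partial_{\bar w}$ to (6.1) at $y=0$ gives $\bar\kappa b_{\bar w}+\kappa\overline{b_w}=O(|\kappa|^2)$, so $b_{\bar w}=O(|\kappa|)$ there. Applying $\partial_w^2$ gives $O(|\kappa|)=-c(s)+O(|\kappa|^2)$.

With $d^2=|y|^2+|\kappa|^2$, Taylor's theorem now yields
$$
\tau=d^2+O(d^3),\qquad b=\kappa+O(d^2).
$$
Hence $r=b/\tau=\kappa/d^2+O(1)$. ∎

The same Taylor expansions show that $\bar\kappa\,r(s,w(s)+|\kappa|Y)\to(1+|Y|^2)^{-1}$ in $C^2_{\rm loc}$ as $s\to s_0$.

**Proof of Theorem 4(b).** Apply Lemma 6.1 at each $(s_+,w_j)$. For $s>s_+$ we have $\tau>0$, so $\kappa_j(s)\ne0$. With $s=1/(4t)$, put
$$
z_j(t)=2t\,w_j(s),\qquad\lambda_j(t)=2t\,\kappa_j(s)\,e^{i\,\mathrm{Re}\,z_j(t)^2/2t}.
$$
Freezing the phase in (3.4) at $z_j(t)$ costs $O(1)$, because $|z-a|\,|Q_{\lambda,a}(z)|\le1$. Away from the points $z_j$, use Lemma 3.1. The remainder $q(t)-\sum_jQ_{\lambda_j,z_j}$ is therefore bounded by $C\langle z\rangle^{-2}$. It converges to $q^*$ almost everywhere, hence in $L^2$. ∎

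## 7. Blow-up solutions

Write $\zeta=\rho e^{i\vartheta}$. For real radial $f$, the ansatz
$$
(u,v)=N(\rho)\big(e^{-i\vartheta}\sin\phi(\rho),\ \cos\phi(\rho)\big) \tag{7.1}
$$
reduces (1.1) to
$$
2f=\phi'+\frac{\sin2\phi}{2\rho},\qquad\frac{N'}N=-\frac{\sin^2\phi}\rho . \tag{7.2}
$$
Let $X_+\subset X$ consist of the pairs with $u$ odd and $v$ even. Then $X=X_+\oplus JX_+$, and $\mathcal T_f$ preserves both summands when $f$ is even.

### 7.1 Sharpness in Theorem 2

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take
$$
\phi=\tfrac\pi2-\chi(\rho/L)\big(\tfrac\pi2-\arctan\rho\big),
$$
and define $f_0$ by (7.2). Then $f_0\in C_c^\infty$ is nonnegative. It equals $Q_{1,0}$ for $\rho\le L$, and it is $O(\rho^{-2})$ uniformly in $L$. So $M(f_0)\to\pi$ as $L\to\infty$.

Formula (7.1) gives a zero mode $\Phi_0=(u_0,v_0)\in X_+$, which we normalize to equal $(1/\zeta,0)$ for $\rho\ge2L$. Hence $(1,0)\in E(e^{-i\theta_{1,0}}f_0)$, and this datum blows up by Theorem 1. ∎

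### 7.2 Proof of Theorem 5(a)

We may assume $\epsilon<\pi$. Fix $f_0$ as above with $M(f_0)<\pi+\epsilon/2$.

*Reduction to a scalar.* By Corollary 2.2, the kernel of $I-\mathcal T_{f_0}$ in $X_+$ is $\mathbb C\Phi_0$. Put $\ell(u,v)=\int f_0(\bar u_0u+\bar v_0v)$, so that $\ell\Phi_0>0$. The equations for $\Phi_0$ give
$$
\ell\,\mathcal T_k(u,v)=\int(k\bar v_0v+\bar k\bar u_0u). \tag{7.3}
$$
In particular, $\ell\,\mathcal T_{f_0}=\ell$. Hence
$$
G_0=I-\mathcal T_{f_0}+\frac{\Phi_0\,\ell(\cdot)}{\ell\Phi_0}
$$
is invertible on $X_+$, with $G_0\Phi_0=\Phi_0$ and $\ell G_0=\ell$. For small even $k\in L^2$, put $B=(G_0-\mathcal T_k)^{-1}$ and
$$
\Delta(k)=\ell B\Phi_0-\ell\Phi_0=\ell\,\mathcal T_k\Phi_0+\ell\,\mathcal T_kB\,\mathcal T_k\Phi_0. \tag{7.4}
$$
By the inversion formula for a rank-one perturbation, $f_0+k$ has a zero mode exactly when $\Delta(k)=0$. Otherwise,
$$
\|(I-\mathcal T_{f_0+k})^{-1}\|\asymp|\Delta(k)|^{-1}. \tag{7.5}
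$$

*Prescribing the order of vanishing.* Let $\beta$ be smooth, even and supported in $1<|\zeta|<2$. For large $R$, put
$$
q_0=f_0+R^{-7/4}\beta(\cdot/R),\qquad k_\sigma=e^{i\theta_{\sigma/R^2,\,0}}q_0-f_0,\qquad|\sigma|\le1 .
$$
On the support of $f_0$, we have $k_\sigma=O(R^{-2})$. Also $\|\Phi_0\|_{L^4(|\zeta|>R)}=O(R^{-1/2})$. Therefore
$$
\|k_\sigma\|_2=O(R^{-3/4}),\qquad\|\mathcal T_{k_\sigma}\Phi_0\|_4=O(R^{-5/4}),
$$
and the same bounds hold for the $\sigma$-derivatives. The last term in (7.4) is thus $O(R^{-2})$. By (7.3),
$$
R^{7/4}\Delta(k_\sigma)=\int e^{-2i\sigma\,\mathrm{Re}\,\zeta^2}\,\frac{\overline{\beta(\zeta)}}{|\zeta|^2}\,d\zeta+O(R^{-1/4})\quad\text{in }C^n([-1,1]). \tag{7.6}
$$

The functions $(\mathrm{Re}\,\zeta^2)^j|\zeta|^{-2}$, $0\le j\le n$, are even and linearly independent on the annulus. So there is a real-linear family $\beta_a$, $a\in\mathbb C^{n+1}$, for which the integral in (7.6) has $n$-jet $a$ at $\sigma=0$.

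The $n$-jet of the left side is then a continuous function of $a$. It equals $a+O(R^{-1/4})$, uniformly for $|a|\le2$. For large $R$, Brouwer's theorem gives an $a$ for which this jet is $(0,\dots,0,1)$. Fix such $R$ and $a$, with $R$ so large that $M(q_0)<\pi+\epsilon$. Then $\Delta(k_\sigma)$ vanishes to order exactly $n$ at $\sigma=0$.

*Conclusion.* Since $M(q_0)<2\pi$, Proposition 5.2 shows that $w=0$ is the only zero of $\tau(0,\cdot)$, and that it has order two. As $\tau$ is even, Lemma 6.1 applies with $w(s)=0$. By Corollary 2.2, Lemma 5.1(2) and (7.5),
$$
|\kappa(s)|\asymp\tau(s,0)^{1/2}\asymp|s|^n .
$$
Since $E$ is compact, it therefore has no point with $0<s\le T$, provided $T$ is small.

By Lemmas 3.1 and 3.2, $r(T-t,z)$ is a Schwartz solution of (DS) on $[0,T)$. Its mass is $M(q_0)$, by Proposition 5.2. Its supremum norm is $|\kappa(T-t)|^{-1}+O(1)$, and $\kappa$ is smooth, so this norm is asymptotic to $c(T-t)^{-n}$. For small $T$, the $C^2$ convergence noted after Lemma 6.1 shows that $|r(T,\cdot)|$ has a single global maximum. ∎

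### 7.3 Proof of Theorem 5(b)

Let $\varphi=e^{-|\zeta|^2}$, so that $M(A\varphi)=\pi A^2/2$. Scattering for $A\le\sqrt2$ follows from Theorem 2.

*Step 1: on $X_+$, the operator $\mathcal T_\varphi$ has an eigenvalue greater than $2/3$.* Put $H=\varphi^{1/2}\mathcal C\varphi^{1/2}$, acting from even to odd $L^2$ functions. Since $\mathcal C^*=-\bar{\mathcal C}$, the nonzero eigenvalues of $\mathcal T_\varphi|_{X_+}$ agree, with algebraic multiplicity, with those of the self-adjoint operator
$$
\begin{pmatrix}0&H\\H^*&0\end{pmatrix}.
$$
The largest is $\|H\|$. Using $\mathcal C(\varphi^3)=(1-\varphi^3)/(3\zeta)$, we find
$$
\|H\|^2\ge\frac{\|H\varphi^{5/2}\|_2^2}{\|\varphi^{5/2}\|_2^2}=\frac59\int_0^\infty\frac{e^{-x}(1-e^{-3x})^2}x\,dx=\frac59\log\frac{16}7>\frac49 .
$$

*Step 2: there is only one eigenvalue greater than $1/2$, and it is simple.* Let $\mu>1/2$ be an eigenvalue and put $f=\varphi/\mu$. Then $M(f)<2\pi$. By Corollary 2.2, there is a unique eigenfunction in $X_+$ with $\int fv=\pi$, so $\mu$ is simple.

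By uniqueness, this eigenfunction is invariant under the symmetries
$$
(u,v)\mapsto\big(e^{i\alpha}u(e^{i\alpha}\zeta),\,v(e^{i\alpha}\zeta)\big),\qquad (u,v)\mapsto\big(\overline{u(\bar\zeta)},\,\overline{v(\bar\zeta)}\big).
$$
It therefore has the form (7.1). Since $|N|$ is nonincreasing and $u(0)=0$, we may assume, after a change of sign, that $N>0$ and $\phi(0)=0$. By (2.1), $\cos\phi\to0$ at infinity.

By (7.2), $\phi>0$ for $\rho>0$, and $\phi'>0$ whenever $\phi\in[\pi/2,\pi]$. If $\phi$ reached $\pi/2$, its limit would thus be at least $3\pi/2$. The inequality $(a+b)^2\ge4(ab)_+$ would then give
$$
M(f)=\frac\pi2\int_0^\infty\Big(\phi'+\frac{\sin2\phi}{2\rho}\Big)^2\rho\,d\rho\ \ge\ \pi\int_0^\infty\big((\sin^2\phi)'\big)_+\,d\rho\ \ge\ 2\pi,
$$
a contradiction. So $0<\phi<\pi/2$. Two eigenfunctions of this kind cannot be orthogonal in $L^2(\varphi\,d\zeta)$. Hence $\mu$ is unique.

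*Step 3: a degree argument.* Let $q_0$ have the two symmetries in the theorem. Then every $f_{s,0}$ has them too. A direct substitution shows that $\mathcal T_{s,0}$ commutes with the antilinear involution
$$
\Sigma(u,v)(\zeta)=\big(-i\,\overline{u(i\bar\zeta)},\ \overline{v(i\bar\zeta)}\big)
$$
of $X_+$. So $\mathcal T_{s,0}$ acts on the real Banach space of fixed points of $\Sigma$, whose complexification is $X_+$.

When $I-\mathcal T_{s,0}$ is invertible, its Leray–Schauder index on this real space is $(-1)^k$. Here $k$ counts the real eigenvalues greater than $1$, with algebraic multiplicity. For large $s$, we have $\|\mathcal T_{s,0}^2\|<1$, so the index is $+1$.

For $q_0=A\varphi$ with $3/2\le A<2$, Steps 1 and 2 show that the index at $s=0$ is $-1$. The same holds for all symmetric data close to $A\varphi$ in $L^2$. By homotopy invariance, $(s,0)\in E(q_0)$ for some $s>0$. Theorem 1 gives finite-time blow-up. ∎
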